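# Normal approximation over convex sets up to the critical dimension

Claude

*Autonomous unpublished manuscript*

**Summary.** We determine how fast the dimension $d$ may grow with the sample size $n$ if a standardized sample mean is to be approximately normal on all convex sets. Under a fourth moment condition, the error is $O\{(d+d^{3/4}\log^{5/2}n)\,n^{-1/2}\}$. The leading term cannot be improved, and the approximation is uniformly valid if and only if $d=o(n^{1/2})$. Earlier bounds required $d=o(n^{2/5})$. The proof replaces a convex set by a family of similar contours, a device taken from the extended empirical likelihood.

## 1. Introduction

The coverage of many confidence regions rests on the probability that a standardized sum $W=n^{-1/2}(\xi_1+\dots+\xi_n)$ of independent vectors in $\mathbb R^d$ falls in a convex set. The accuracy of the normal approximation to such probabilities is measured by
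$$\rho(W)=\sup_K|\mathrm{pr}(W\in K)-\gamma(K)|,$$
where $\gamma$ is the standard normal law and $K$ ranges over closed convex sets. Allowing all Borel convex sets gives the same supremum. A basic question is how large $d$ may be before $\rho(W)$ ceases to be small. Portnoy (1986) singled out $d^2/n$ as the critical quantity, and gave an example in which uniform normal approximation fails unless it tends to zero. The general upper bounds fall well short of this threshold.

For summands of length about $d^{1/2}$, there are three main approaches: [1] the third moment bounds of Götze (1991), Bentkus (2003, 2005) and Raič (2019), [2] the Wasserstein bounds of Zhai (2018), Eldan, Mikulincer and Zhai (2020) and Bonis (2020), and [3] the fourth moment bound of Fang and Koike (2024). The first gives $\rho(W)=O(d^{7/4}n^{-1/2})$, which requires $d=o(n^{2/7})$. The second reaches $d=o(n^{2/5})$, but with a slower rate in $n$. The third gives $O(d^{5/4}n^{-1/2}\log n)$, the best rate known to us when $d$ grows like a power of $n$. In all three, the main error term is multiplied by a power of the largest Gaussian surface area of a convex set, which is of order $d^{1/4}$ (Ball, 1993; Nazarov, 2003). Much better bounds exist for rectangles and polytopes with few facets (Chernozhukov, Chetverikov and Kato, 2017; Fang et al., 2023; Gao and Zhang, 2026; Lopes and Masini, 2026), but they deteriorate with the number of facets. To our knowledge, the range between $n^{2/5}$ and $n^{1/2}$ has remained open for general convex sets.

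In this paper, we close that gap. Our starting point is the extended empirical likelihood of Tsao and Wu (2013). They expand each likelihood contour by a similarity mapping, and show that a small expansion can reproduce the Bartlett correction. A change of scale thus absorbs an error of distributional approximation while preserving shape. We apply this idea to an arbitrary convex set. After averaging over its expanded copies, the curvature terms in the normal approximation can be traded for a change of scale, and the surface area drops out of the leading term. A second ingredient is a way of removing Gaussian smoothing that costs almost no enlargement of the set. Throughout, $C$ and $c$ denote positive absolute constants whose values may change, and $Z$ is a standard normal vector independent of everything else.

## 2. Normal approximation over convex sets

### 2.1. Preliminaries

By a standardized sum we mean a finite sum $V=\sum_iX_i$ of independent centred vectors with $\sum_iE(X_iX_i^T)=I$. We consider two settings.

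*Condition 1.* The summands satisfy $|X_i|\le t$. We write $\mathcal W(t)$ for the class of such standardized sums.

*Condition 2.* The summands are $X_i=n^{-1/2}\xi_i$, where $\xi_1,\dots,\xi_n$ are independent copies of a centred vector $\xi$ with identity covariance and $E(|\xi|^2\xi\xi^T)\preceq R^2d\,I$.

Taking traces in Condition 2 shows that $R\ge1$. Our bounds are expressed through
$$B(t)=td^{1/2}+td^{1/4}\{\log(e+1/t)\}^{5/2},$$
which satisfies $B(kt)\le kB(t)$ for $k\ge1$. For small $t$ we put $L=\log(1/t)$.

We pass from $V$ to $Z$ along the path
$$V_s=aV+s^{1/2}Z,\qquad a=(1-s)^{1/2},\quad 0<s<1 .$$
Conditioning on $Z$ shows that $\rho(V_s)\le\rho(V)$. Write $P_sf(x)=Ef(x+s^{1/2}Z)$, and let $\Delta$ denote the Laplacian. The last part of the path is handled by a standard argument.

**Lemma 1.** *Let $V$ be a standardized sum and $\delta^2=\sum_iE|X_i|^4$. Then $|Ef(V_{1/2})-Ef(Z)|\le C\delta$ for every Borel function $f:\mathbb R^d\to[0,1]$.*

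Under Condition 1, $\delta\le td^{1/2}$, which is the order we aim for. The difficulty lies in the first part of the path, where there is little smoothing.

### 2.2. Averaging over similar contours

For a closed convex set $K$ and $0<\eta\le1$, define
$$f_K(x)=\frac1\eta\int_0^\eta 1(x\in e^uK)\,du. \tag{1}$$
The sets $e^uK$ all have the shape of $K$. They need not be nested, since $K$ may not contain the origin. Lemma 2 gives the two properties of $f_K$ that we need.

**Lemma 2.** *(i) For every closed convex set $A$ there are closed convex sets $K_1,K_2$ such that $f_{K_1}\le1_A\le f_{K_2}$ and $|Ef_{K_j}(Z)-\gamma(A)|\le C\eta d^{1/2}$ for $j=1,2$.*

*(ii) Let $V$ be a standardized sum and $g(s)=Ef_K(V_s)$. Then*
$$-E(\Delta P_sf_K)(aV)=\frac{\mathrm{pr}(V_s\in e^\eta K)-\mathrm{pr}(V_s\in K)}{\eta}-2(1-s)g'(s). \tag{2}$$

The left side of (2) controls the average curvature of the smoothed contours. The first term on the right is the effect of a similarity expansion, and is at most $Cd^{1/2}+2\rho(V)/\eta$. For normal $V$, the derivative of probability under expansion is the total convex influence of De, Nadimpalli and Servedio (2022), up to normalization. The value of (2) is that it holds for sums that are far from smooth. It leads to the following bound.

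**Lemma 3.** *Let $\Lambda$ exceed a sufficiently large absolute constant. If $t\le1/\Lambda$, $V\in\mathcal W(2t)$ and $\Lambda^2t^2L^3\le s_0\le1/2$, then*
$$\rho(V_{s_0})\le C\Lambda B(t)+C\rho(V)/\Lambda ,$$
*where $C$ does not depend on $\Lambda$.*

### 2.3. Sums of bounded vectors

Lemma 3 applies after noise with standard deviation $\sigma$, slightly larger than $t$, has been added to each coordinate. This noise has length $\sigma d^{1/2}$. Enlarging $K$ by that amount would cost $\sigma d^{3/4}$ and bring back the rate of Fang and Koike (2024). We instead extract the noise from a small random fraction of the summands, so that an enlargement by $C\sigma L$ is enough.

**Lemma 4.** *Suppose that $W\in\mathcal W(t)$, $t\le\min(e^{-1},d^{-1/2})$, $\sigma\ge2t$ and $\sigma^2L\le1/32$. There are $V\in\mathcal W(2t)$ and $s,s'\in[\sigma^2/2,2\sigma^2]$ such that*
$$\rho(W)\le\max\{\rho(V_s),\rho(W_{s'})\}+C(d^{1/4}\sigma L+d^{1/2}\sigma^2L).$$

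Lemmas 3 and 4 bound the worst error in terms of a small multiple of itself. Solving this inequality, in the manner of Götze (1991) and Bentkus (2003), gives our first main result.

**Theorem 1.** *Under Condition 1,*
$$\rho(W)\le C\big[td^{1/2}+td^{1/4}\{\log(e+1/t)\}^{5/2}\big].$$

### 2.4. The critical dimension

Boundedness can be dropped for identically distributed summands. The short summands carry most of the variance in every direction. Once Theorem 1 has replaced them by a normal vector, they smooth the long ones.

**Theorem 2.** *Under Condition 2,*
$$\rho(W)\le CR\,\frac{d+d^{3/4}\{\log(en)\}^{5/2}}{n^{1/2}}. \tag{3}$$

The next result is in the spirit of Portnoy's example. We include it to show that the leading term of (3) is attained by convex sets within our class.

**Theorem 3.** *For all $n$ and $d$, there is a vector $\xi$ satisfying Condition 2 with $R^2=5$ for which $\rho(W)\ge c\min(1,dn^{-1/2})$.*

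If $d\le n^{1/2}$, the second term of (3) is at most $CRn^{-1/8}\{\log(en)\}^{5/2}$. If $\log(en)\le d^{1/10}$, it is no larger than the first term. We therefore have the following.

**Corollary 1.** *Fix $R^2\ge5$, and let $\rho_{n,d}$ be the supremum of $\rho(W)$ under Condition 2. As $n\to\infty$, $\rho_{n,d}\to0$ if and only if $d=o(n^{1/2})$. Whenever $\log(en)\le d^{1/10}$, $\rho_{n,d}$ is of exact order $\min(1,dn^{-1/2})$.*

## 3. Examples

Table 1 compares Theorem 2 with earlier bounds when $R$ is fixed.

**Table 1.** *Orders of the bounds on $\rho(W)$ under Condition 2*

| Source | Bound | Admissible dimension |
|---|---|---|
| Bentkus (2003), Raič (2019) | $d^{7/4}n^{-1/2}$ | $o(n^{2/7})$ |
| Zhai (2018), bounded $\xi$ | $d^{5/6}n^{-1/3}\log^{2/3}n$ | $n^{2/5}$, up to logarithms |
| Fang and Koike (2024) | $d^{5/4}n^{-1/2}\log n$ | $n^{2/5}$, up to logarithms |
| Theorem 2 | $(d+d^{3/4}\log^{5/2}n)\,n^{-1/2}$ | $o(n^{1/2})$ |

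*Bounded observations:* Condition 2 holds if $|\xi|\le Rd^{1/2}$. This covers standardized multinomial vectors whose cell probabilities are all of order $1/d$. No density or Cramér condition is needed.

*Observations with bounded kurtosis:* Condition 2 holds if $E(v^T\xi)^4\le R^2$ for all unit vectors $v$, by the Cauchy–Schwarz inequality. This covers log-concave vectors, and vectors with independent coordinates and bounded fourth moments. We do not claim that $n^{1/2}$ is the critical dimension for these narrower classes.

In both examples, let $\bar X$ be the sample mean of observations with known covariance $\Sigma$, and let $K$ be a nonrandom convex set with $\gamma(K)=1-\alpha$. The confidence region $\{\theta:n^{1/2}\Sigma^{-1/2}(\bar X-\theta)\in K\}$ has coverage error at most (3), whatever the shape of $K$.

## 4. Discussion

The critical dimension for convex sets is $n^{1/2}$, and the Gaussian surface area affects only the second term of the bound. Two questions remain. First, the logarithm in (3) comes from our method: it is absent from Bentkus's bound, which is better when $d$ is fixed. We have not determined the exact order of $\rho_{n,d}$ when $\log(en)>d^{1/10}$ and $d$ is unbounded. Second, we have not decided whether the factor $d^{1/4}$ can be removed from Bentkus's inequality under third moments alone. Summands of very different lengths in different directions would seem to call for a separate expansion factor in each direction.

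## Appendix

We first list the standard results that we use. Let $K^\varepsilon$ be the closed $\varepsilon$-neighbourhood of $K$, and let $K^{-\varepsilon}$ be the set of centres of closed $\varepsilon$-balls contained in $K$.

(a) For convex $K$, both $\gamma(K^\varepsilon\setminus K)$ and $\gamma(K\setminus K^{-\varepsilon})$ are at most $Cd^{1/4}\varepsilon$ (Ball, 1993; Bentkus, 2003). If $Z_1,Z_2$ are jointly normal standard vectors with cross-covariance $(1-u)I$, $0\le u\le1$, then $\mathrm{pr}(Z_1\in K,Z_2\notin K)\le Cd^{1/4}u^{1/2}$ (Ball, 1993; Ledoux, 1994).

(b) The variable $\log|Z|$ is independent of $Z/|Z|$ and has density at most $Cd^{1/2}$. The total variation distance between $Z$ and $bZ$ is at most $Cd^{1/2}|\log b|$.

(c) If $|f|\le1$, orthogonality of Hermite polynomials gives $\|\nabla^kP_sf\|_{\rm HS}\le(k!)^{1/2}s^{-k/2}$, where $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. If $\gamma(A)=m$, Jensen's inequality gives $|E\{Z1_A(Z)\}|^2\le2m^2\log(1/m)$.

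(d) If $U\ge0$ is convex and $\ell$-Lipschitz, and $\omega$ is a vector of independent uniform signs, then $\mathrm{pr}\{U(\omega)=0\}\,\mathrm{pr}\{U(\omega)\ge u\}\le\exp\{-u^2/(16\ell^2)\}$ (Talagrand, 1988).

(e) If the $Y_i$ are independent, $|Y_i|\le t$ and $\sum_iE(Y_iY_i^T)=mI$, then all eigenvalues of $\sum_iY_iY_i^T$ lie in $[m/2,2m]$, except with probability at most $2d\exp\{-m/(8t^2)\}$ (Tropp, 2012).

We also use the interpolation formula of Stein's method (Götze, 1991). Let $V$ be a standardized sum, $0\le f\le1$ and $g(s)=Ef(V_s)=E(P_sf)(aV)$. Put $J=E(\Delta P_sf)(aV)$ and $J_1=E\{V^T(\nabla P_sf)(aV)\}$. The heat equation gives
$$g'(s)=J/2-J_1/(2a). \tag{A1}$$
Let the $\tilde X_i$ be independent copies of the $X_i$, and let $\theta$ be an independent uniform variable on $[0,1]$. Write $G=\nabla^2P_sf$ and $h_i=a(\theta\tilde X_i-X_i)$. Since $\tilde X_i$ is centred,
$$J_1=\sum_iE\big[\tilde X_i^T\{\nabla P_sf(aV-aX_i+a\tilde X_i)-\nabla P_sf(aV-aX_i)\}\big]=a\sum_iE\{\tilde X_i^TG(aV+h_i)\tilde X_i\}.$$
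Also $J=\sum_iE\{\tilde X_i^TG(aV)\tilde X_i\}$. Hence
$$2g'(s)=\sum_iE\big[\tilde X_i^T\{G(aV)-G(aV+h_i)\}\tilde X_i\big]. \tag{A2}$$

*Proof of Lemma 1.* We may assume that $\delta\le1$. For $s\ge1/2$, Taylor expansion in (A2) and (c) give
$$2g'(s)=-\sum_iE\,\nabla^3P_sf(aV)[\tilde X_i,\tilde X_i,h_i]+O(\delta^2).$$
In the terms arising from the part $-aX_i$ of $h_i$, replace $V$ by $V-X_i$. The total cost is $O(\delta^2)$, and the resulting terms vanish because $X_i$ is centred.

The remaining terms sum to at most $C\|T\|_{\rm HS}$ in absolute value, where $T=\sum_iE(X_i^{\otimes3})$. The coordinate functions are orthonormal for the sum of the laws of the $X_i$. Bessel's inequality, applied to the matrix-valued function $xx^T$, gives $\|T\|_{\rm HS}\le\delta$. Thus $|g'(s)|\le C\delta$. Since $g(s)\to Ef(Z)$ as $s\to1$, the lemma follows. ∎

*Proof of Lemma 2.* For (i), take $K_1=A\cap e^{-\eta}A$ and $K_2=\bigcup_{0\le u\le\eta}e^{-u}A$. Both are closed and convex, and $e^uK_1\subset A\subset e^uK_2$ for $0\le u\le\eta$. This gives the inequalities between the functions.

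Each ray from the origin meets $A$ in an interval. On that ray, $K_j$ differs from $A$ by an interval of logarithmic length at most $\eta$. By (b), both $|\gamma(K_j)-\gamma(A)|$ and $|Ef_{K_j}(Z)-\gamma(K_j)|$ are at most $C\eta d^{1/2}$.

For (ii), write $f=f_K$ and compute the derivative $Q$ of $Ef(e^{-u}V_s)$ at $u=0$ in two ways. By (1),
$$Ef(e^{-u}V_s)=\eta^{-1}\int_u^{u+\eta}\mathrm{pr}(V_s\in e^vK)\,dv.$$
The integrand is continuous because $V_s$ has a density, so $Q$ is the first term on the right of (2). On the other hand, $Ef(e^{-u}V_s)=E(P_{se^{-2u}}f)(e^{-u}aV)$, so $Q=-sJ-aJ_1$. With (A1) this gives $2a^2g'=J+Q$, which is (2). ∎

*Proof of Lemma 3.* Fix a closed convex $K$, which we may assume has nonempty interior. Put $\eta=\Lambda t$, $f=f_K$ and $D=\rho(V)$. For $s_0\le s\le1/2$, let
$$r=(s/2)^{1/2},\qquad b=4t/r,\qquad\lambda=\{8\log(e/s)\}^{1/2},\qquad\varphi=P_{s/2}f .$$
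Then $1\le\lambda\le CL^{1/2}$, $|h_i|/r\le b$ and $b\lambda\le C/\Lambda\le1$.

We first move all the Hessians in (A2) to a common point. Since $P_sf=P_{s/2}\varphi$, shifting the normal density gives
$$G(y+h)=E\big[\nabla^2\varphi(y+rZ)\exp\{h^TZ/r-|h|^2/(2r^2)\}\big].$$
Let $\tilde E$ denote expectation over $\theta$ and the $\tilde X_i$ only. Then (A2) becomes
$$2g'(s)=E\,\mathrm{tr}\{M\,\nabla^2\varphi(aV+rZ)\},\qquad M=\sum_i\tilde E(c_i\tilde X_i\tilde X_i^T),$$
where $c_i=1-\exp\{h_i^TZ/r-|h_i|^2/(2r^2)\}$.

Let $I_i$ be the indicator of the event $|h_i^TZ|>\lambda|h_i|$. Write $M=M_1+M_2$, where $M_1$ has $c_i(1-I_i)$ in place of $c_i$, and $M_2$ has $c_iI_i$. Since $|c_i|(1-I_i)\le Cb\lambda$ and $\sum_i\tilde E(\tilde X_i\tilde X_i^T)=I$, the operator norm of $M_1$ is at most $Cb\lambda$.

For any matrix $A$, we have $\sum_i\tilde E|A\tilde X_i|^2=\|A\|_{\rm HS}^2$. The Cauchy–Schwarz inequality therefore gives $\|M_2\|_{\rm HS}^2\le\sum_i\tilde E(|\tilde X_i|^2c_i^2I_i)$. Given $h_i$, we have $E(c_i^4)\le Cb^4$ and $E(I_i)\le2e^{-\lambda^2/2}$. Hence
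$$E\|M_2\|_{\rm HS}^2\le Cdb^2e^{-\lambda^2/4}\le Cdb^2s^2.$$
By (c), $\|\nabla^2\varphi\|_{\rm HS}\le C/s$. Writing $\|\cdot\|_1$ for the trace norm, we obtain
$$|g'(s)|\le Cb\lambda\,E\|\nabla^2\varphi(aV+rZ)\|_1+Cbd^{1/2}. \tag{A3}$$

We now use convexity. The function $\varphi$ is the average over $u\in[0,\eta]$ of $\varphi_u=P_{s/2}1_{e^uK}$, and each $\varphi_u$ is log-concave (Prékopa, 1973). Thus $\nabla\varphi_u\nabla\varphi_u^T/\varphi_u-\nabla^2\varphi_u$ is positive semidefinite, and
$$\|\nabla^2\varphi_u\|_1\le-\Delta\varphi_u+2|\nabla\varphi_u|^2/\varphi_u. \tag{A4}$$
Evaluate (A4) at $aV+rZ$, take expectations and average over $u$. The first term on the right becomes the left side of (2). By Lemma 2(ii) and (b), it is at most $Cd^{1/2}+2D/\eta+2|g'(s)|$.

For the second term, put $m=\min(\varphi_u,1-\varphi_u)$. Applying (c) to a set or to its complement gives
$$|\nabla\varphi_u|^2/\varphi_u\le2r^{-2}m\log(1/m)\le4(Lm+t)/s.$$
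With $Y=aV+rZ$ and independent copies $Z',Z''$ of $Z$,
$$E\,m(Y)\le2E\{\varphi_u(1-\varphi_u)(Y)\}=2\,\mathrm{pr}(Y+rZ'\in e^uK,\;Y+rZ''\notin e^uK).$$
Given $Z,Z',Z''$, the last event states that $V$ lies in the difference of two nested closed convex sets. Replacing $V$ by a standard normal vector changes its probability by at most $2D$. The two vectors in the event are then standard normal with cross-covariance $(1-s/2)I$. By (a), $E\,m(Y)\le C(D+d^{1/4}s^{1/2})$.

Substituting these bounds in (A3), we find
$$|g'(s)|\le\frac{Ct\lambda}{s^{1/2}}\Big\{|g'(s)|+d^{1/2}+\frac D\eta+\frac{LD}s+\frac{Ld^{1/4}}{s^{1/2}}+\frac ts\Big\}.$$
The factor outside the braces is at most $C/\Lambda$, so for large $\Lambda$ the term $|g'(s)|$ can be absorbed on the left. Integrate over $[s_0,1/2]$. For the terms $d^{1/2}$ and $D/\eta$, use $\int_0^1\lambda s^{-1/2}ds\le C$; for the others, use $\lambda\le CL^{1/2}$. The result is
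$$|g(s_0)-g(1/2)|\le C\Big(td^{1/2}+\frac{tD}\eta+\frac{tL^{3/2}D}{s_0^{1/2}}+td^{1/4}L^{5/2}\Big)\le CB(t)+\frac{CD}\Lambda .$$
Lemma 1 gives $|g(1/2)-Ef(Z)|\le Ctd^{1/2}$. Applying these two bounds to the sets $K_1$ and $K_2$ of Lemma 2(i) completes the proof. ∎

*Proof of Lemma 4.* Put $p=16\sigma^2L\le1/2$. Let the $\beta_i$ be independent Bernoulli variables with mean $p$, and define
$$Y_i=\beta_i(X_i-\tilde X_i)/2,\qquad\bar W=\sum_i(X_i-Y_i),\qquad H=\sum_iY_iY_i^T.$$
When $\beta_i=1$, exchanging $X_i$ and $\tilde X_i$ changes the sign of $Y_i$ and leaves $X_i-Y_i$ unchanged. Hence $W$ has the law of $\bar W+\sum_i\omega_iY_i$, with independent uniform signs $\omega_i$.

The summands of $\bar W$ are independent, centred and bounded by $t$, and $\bar W$ has covariance $(1-p/2)I$. Thus $V=(1-p/2)^{-1/2}\bar W$ belongs to $\mathcal W(2t)$. Also $E(H)=pI/2$. By (e), the event $pI/4\preceq H\preceq pI$ fails with probability at most $2dt^4\le t$.

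Let $K$ be nonempty, closed and convex, and let $U$ be the distance to $K$. Condition on $\bar W$ and the $Y_i$. Suppose that $pI/4\preceq H\preceq pI$, and that the conditional probability of $\bar W+\sum_i\omega_iY_i\in K$ is at least $t$. The function $\omega\mapsto U(\bar W+\sum_i\omega_iY_i)$ is convex and $p^{1/2}$-Lipschitz, so (d) gives
$$EU\Big(\bar W+\sum_i\omega_iY_i\Big)\le C(pL)^{1/2}. \tag{A5}$$

We replace the signs by normal variables. Let the $\zeta_i$ be independent standard normal, and let $\bar\zeta_i$ be $\zeta_i$ clipped to $[-\kappa,\kappa]$, where $\kappa=2L^{1/2}$. Each $\bar\zeta_i/\kappa$ is centred and lies in $[-1,1]$. By convexity, (A5) remains true with $\bar\zeta_i/\kappa$ in place of $\omega_i$. Moreover,
$$E\Big|\sum_i(\zeta_i-\bar\zeta_i)Y_i\Big|^2\le e^{-\kappa^2/2}\,\mathrm{tr}(H)\le t^2dp\le p,$$
so (A5) also holds with $\zeta_i/\kappa$ in place of $\omega_i$, after increasing $C$.

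The normal vector $\sum_i\zeta_iY_i/\kappa$ has covariance $H/\kappa^2\succeq\sigma^2I$. Jensen's inequality now gives $EU(\bar W+\sigma Z)\le C\sigma L$. By Gaussian concentration, $\bar W+\sigma Z\in K^\varepsilon$ with conditional probability at least $1-t$, where $\varepsilon=C\sigma L$. Removing the conditioning, we obtain
$$\mathrm{pr}(W\in K)\le\mathrm{pr}(\bar W+\sigma Z\in K^\varepsilon)+3t. \tag{A6}$$

The reverse bound is simpler. If $x\notin K$, a separating hyperplane shows that $\mathrm{pr}(x+\sigma Z\in K^{-\varepsilon})\le\exp\{-\varepsilon^2/(2\sigma^2)\}\le t$. Hence
$$\mathrm{pr}(W\in K)\ge\mathrm{pr}(W+\sigma Z\in K^{-\varepsilon})-t. \tag{A7}$$

Finally, $\bar W+\sigma Z=b_1V_s$ and $W+\sigma Z=b_2W_{s'}$, where
$$b_1^2=1-p/2+\sigma^2,\qquad b_2^2=1+\sigma^2,\qquad s=\sigma^2/b_1^2,\qquad s'=\sigma^2/b_2^2.$$
By (a) and (b), both $\gamma(K^\varepsilon/b_1)$ and $\gamma(K^{-\varepsilon}/b_2)$ are within $C(d^{1/4}\varepsilon+d^{1/2}p)$ of $\gamma(K)$. The lemma follows from (A6) and (A7). ∎

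*Proof of Theorem 1.* Fix $d$, and let $\Gamma$ be the supremum of $\rho(W)/B(t)$ over $t>0$ and $W\in\mathcal W(t)$. Bentkus (2005) proved that $\rho(W)\le Cd^{1/4}\sum_iE|X_i|^3$. This is at most $Cd^{5/4}t$, so $\Gamma$ is finite.

Take $\sigma^2=2\Lambda^2t^2L^3$. There is $t_0>0$, depending only on $\Lambda$, such that $td^{1/2}\le t_0$ implies the hypotheses of Lemmas 3 and 4, as well as $\sigma^2L\le t$. In that case the two lemmas give
$$\rho(W)\le C\Lambda B(t)+C\Gamma B(2t)/\Lambda\le(C\Lambda+2C\Gamma/\Lambda)B(t).$$
If $td^{1/2}>t_0$, then $\rho(W)\le1\le B(t)/t_0$. Choose the absolute constant $\Lambda$ so that $2C/\Lambda\le1/2$. Then $\Gamma\le\max(1/t_0,\,C\Lambda+\Gamma/2)$, which bounds $\Gamma$ independently of $d$. ∎

*Proof of Theorem 2.* Put $\tau=R(d/n)^{1/2}$. It suffices to show that $\rho(W)\le CB(\tau)$. Call $X_i$ short if $|X_i|\le4\tau$, and long otherwise. Let $q$ be the probability of being short. Let $\mu$ and $\Sigma/n$ be the conditional mean and covariance of a short summand.

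Markov's inequality gives $q\ge15/16$, and Condition 2 gives $nE\{X_1X_1^T1(X_1\text{ long})\}\preceq I/16$. Since $q\mu=-E\{X_11(X_1\text{ long})\}$, the Cauchy–Schwarz inequality gives $nq\mu\mu^T\preceq I/16$. Therefore $7I/8\preceq q\Sigma\preceq I$.

Let $Y_i=\mu$ if $X_i$ is short and $Y_i=X_i$ otherwise, and let $N$ be the number of short summands. Then $\mathrm{pr}(N<n/2)\le4/n$. Condition on which summands are short and on the values of the long ones.

If $N\ge n/2$, then $W-\sum_iY_i$ is a sum of independent centred vectors bounded by $8\tau$, with covariance $N\Sigma/n\succeq I/4$. After standardization it belongs to $\mathcal W(16\tau)$. By Theorem 1, replacing it by a normal vector with the same covariance changes the probability of any convex set by at most $CB(\tau)$. By (b), changing that covariance to $q\Sigma$ costs on average at most $Cd^{1/2}E|N/n-q|\le C\tau$.

It remains to treat $W'=\sum_iY_i+(q\Sigma)^{1/2}Z$, which has mean zero and identity covariance. Since $q\Sigma\succeq I/2$, it has the law of $V_{1/2}$, where $V=2^{1/2}(\sum_iY_i+Z_0)$ and $Z_0$ is an independent centred normal vector with covariance $q\Sigma-I/2$. Split $Z_0$ into so many independent, identically distributed pieces that the sum of their fourth moments is at most $\tau^2d$. By Jensen's inequality, $\sum_iE|Y_i|^4\le\sum_iE|X_i|^4\le\tau^2d$. Lemma 1 now gives $\rho(W')\le C\tau d^{1/2}$. ∎

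*Proof of Theorem 3.* Let $m=\min(d,\lfloor n^{1/2}\rfloor)$ and $q=1/(4m)$. Give $\xi$ independent coordinates, the first $m$ being standardized Bernoulli variables with success probability $q$ and the rest standard normal. The matrix $E(|\xi|^2\xi\xi^T)$ is diagonal, with entries at most $d-1+4m\le5d$.

It suffices to prove that $\rho(W)\ge cmn^{-1/2}$. The first coordinate of $W$ has an atom of mass at least $cn^{-1/2}$, and a hyperplane is convex. We may therefore assume that $m$ exceeds a large constant.

In this proof, subscripts on $W$ and $Z$ denote coordinates. Put $t=\{nq(1-q)\}^{-1/2}$, so that $2mn^{-1/2}\le tm^{1/2}\le3$. For $j\le m$, $W_j$ is a standardized sum of variables bounded by $t$, with third cumulant $(1-2q)t$. Expanding its characteristic function at $1$ gives
$$E\sin W_j=-e^{-1/2}(1-2q)t/6+O(t^2)\le-ct.$$
The function $v(x)=x^2+\sin x-1$ is convex, with $Ev(Z_j)=0$ and $-Ct\le Ev(W_j)\le-ct$. Put $S(x)=m^{-1/2}\sum_{j\le m}v(x_j)$, and let $\Phi$ be the standard normal distribution function.

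Replace $W_j$ by $Z_j$ in $E\Phi\{S(W)\}$, one coordinate at a time. At step $j$, let $S_j$ be the contribution of the other coordinates to $S$, and put $h(y)=E\Phi(S_j+m^{-1/2}y)$. Since $E(S_j^2)\le C$, we have $h'(0)\ge cm^{-1/2}$.

The third derivative of $h\{v(x)\}-h'(0)v(x)$ is at most $C(1+|x|^3)/m$ in absolute value. By Lindeberg's replacement argument, the expectations of this function at $W_j$ and $Z_j$ differ by at most $Ct/m$. Hence
$$Eh\{v(W_j)\}-Eh\{v(Z_j)\}\le-ctm^{-1/2}+Ct/m.$$
Summing over $j$, and recalling that $m$ is large, gives $|E\Phi\{S(W)\}-E\Phi\{S(Z)\}|\ge ctm^{1/2}$. The function $1-\Phi\{S(x)\}=\int1\{S(x)\le y\}\,d\Phi(y)$ is a mixture of indicators of closed convex sets. Thus $\rho(W)\ge ctm^{1/2}\ge cmn^{-1/2}$. ∎

## References

Ball, K. (1993). The reverse isoperimetric problem for Gaussian measure. *Discrete Comput. Geom.* **10**, 411–20.

Bentkus, V. (2003). On the dependence of the Berry–Esseen bound on dimension. *J. Statist. Plan. Infer.* **113**, 385–402.

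Bentkus, V. (2005). A Lyapunov-type bound in $\mathbb R^d$. *Theory Prob. Appl.* **49**, 311–23.

Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Prob. Theory Rel. Fields* **178**, 827–60.

Chernozhukov, V., Chetverikov, D. & Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. *Ann. Prob.* **45**, 2309–52.

De, A., Nadimpalli, S. & Servedio, R. A. (2022). Convex influences. In *Proc. 13th Innovations in Theoretical Computer Science Conference*.

Eldan, R., Mikulincer, D. & Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Prob.* **48**, 2494–524.

Fang, X. & Koike, Y. (2024). Large-dimensional central limit theorem with fourth-moment error bounds on convex sets and balls. *Ann. Appl. Prob.* **34**, 2065–106.

Fang, X., Koike, Y., Liu, S.-H. & Zhao, Y.-K. (2023). High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.

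Gao, Z. & Zhang, W. (2026). Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.

Götze, F. (1991). On the rate of convergence in the multivariate CLT. *Ann. Prob.* **19**, 724–39.

Ledoux, M. (1994). Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. *Bull. Sci. Math.* **118**, 485–510.

Lopes, M. E. & Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. **1807**, 169–87.

Portnoy, S. (1986). On the central limit theorem in $\mathbb R^p$ when $p\to\infty$. *Prob. Theory Rel. Fields* **73**, 571–83.

Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* **34**, 335–43.

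Raič, M. (2019). A multivariate Berry–Esseen theorem with explicit constants. *Bernoulli* **25**, 2824–53.

Talagrand, M. (1988). An isoperimetric theorem on the cube and the Kintchine–Kahane inequalities. *Proc. Am. Math. Soc.* **104**, 905–9.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comp. Math.* **12**, 389–434.

Tsao, M. & Wu, F. (2013). Extended empirical likelihood for estimating equations. arXiv preprint, June 2013.

Zhai, A. (2018). A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. *Prob. Theory Rel. Fields* **170**, 821–45.
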